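# The section conjecture for hyperelliptic curves over global function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Grothendieck's section conjecture, for the étale fundamental group and up to purely inseparable points, for every non-isotrivial projective hyperelliptic curve over a finitely generated field of odd characteristic. In particular, it holds for every non-isotrivial curve of genus 2 over a global function field of odd characteristic. It also holds for every curve dominating such a curve. The proof uses no local points.

## 1. Introduction

### 1.1. Overview

A smooth projective geometrically connected curve $X$ over a field $K$ determines an extension
$$1\to\pi_1(X_{\bar K})\to\pi_1(X)\to \mathrm{Gal}_K\to 1 .$$
Write $\mathcal S_{X/K}$ for its set of sections up to conjugation by $\pi_1(X_{\bar K})$. Purely inseparable extensions do not change these groups, so points over the perfect closure give a map
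$$h_{X/K}\colon X(K^{\rm perf})\to \mathcal S_{X/K}.$$
Grothendieck [Gro] predicted that this is a bijection in genus at least 2 when $K$ is finitely generated over $\mathbb Q$. In characteristic $p$ one excludes isotrivial curves, those for which $X_{\bar K}$ descends to $\bar{\mathbb F}_p$, because a constant curve has uncountably many sections.

**Conjecture 1.1** (The section conjecture in characteristic $p$). *If $K$ is finitely generated over $\mathbb F_p$ and $X$ is non-isotrivial of genus at least 2, then $h_{X/K}$ is a bijection.*

The usual approach is local. Pop and Stix [PS] showed that a section over a $p$-adic field fixes a valuation. Pajwani [Paj] recast this in terms of étale homotopy types and Berkovich spaces, with a view to other complete fields, including the completions of global function fields. The $p$-adic section conjecture has now been proved by OpenAI [OAI]. With Stoll's work on finite descent [Sto], it gives the conjecture over $\mathbb Q$ for special curves, such as $X_0(N)$, $X_1(N)$ and the Fermat curves [OAI, Zho].

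Over global function fields, Poonen–Voloch [PV] and Creutz–Voloch [CV1] showed that the Brauer–Manin obstruction cuts out the rational points of non-isotrivial curves. These results start from an adelic point, which a section is not known to supply. Even a fixed Berkovich point could be the Gauss point of a smooth model, and that singles out no closed point of the special fibre. We therefore argue globally.

**Theorem 1.2.** *Let $K$ be a finitely generated field of odd characteristic, for example a global function field. Then $h_{X/K}$ is a bijection for every non-isotrivial geometrically hyperelliptic curve $X/K$. In particular, it is a bijection for every non-isotrivial curve of genus 2.*

We know of no earlier result covering all non-isotrivial projective curves of a given genus over a global field. There is no hypothesis on ranks or Tate–Shafarevich groups. The theorem follows from one concerning the following condition.

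> $(*)$ There are an integer $e\ge4$ prime to $p$, an element $\lambda\in\bar K\setminus\bar{\mathbb F}_p$, a connected finite étale cover $Y\to X_{\bar K}$, and a non-constant map $t\colon Y\to\mathbb P^1$ whose ramification indices above $0,1,\lambda,\infty$ are all divisible by $e$.

**Theorem 1.3.** *Let $K$ be finitely generated over $\mathbb F_p$, for any prime $p$. If $X/K$ satisfies $(*)$, then $h_{X/K}$ is a bijection.*

Condition $(*)$ holds for $y^e=f(x)$ when $f$ has four simple roots with non-constant cross-ratio. It also passes to every curve dominating $X$, which gives the following.

**Corollary 1.4.** *Let $K$ be infinite and finitely generated of odd characteristic. Every curve over $K$ has a double cover $X'$ such that the section conjecture holds for $X'$ and for all curves dominating $X'$.*

We do not prove Conjecture 1.1 for a general curve of genus at least 3.

### 1.2. Outline

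Section 2 recalls facts about sections. Section 3 concerns character sums on Jacobians, and rests on the equidistribution theory of Katz and Forey–Fresán–Kowalski [FFK].

Section 4 starts from the discovery of Bogomolov and Tschinkel [BT] that étale covers of hyperelliptic curves dominate a fixed curve. We construct several maps to a constant curve and show that one of them sends a given section to a non-constant point $z$. The input is a divisibility of $L$-functions, of the kind studied in [SV, CV2].

Section 5 locates the section in the fibre over $z$. Over number fields this step uses local points [Sto]. Here we show that the section produces Tate classes in a large family of twists of a surface, which can only happen if it comes from that fibre. Section 6 proves the theorems.

### 1.3. Notation

Unless stated otherwise, curves are smooth, projective and geometrically connected, and $K$ is infinite and finitely generated over $\mathbb F_p$. Finite extensions may be inseparable. Let $k=\mathbb F_q$ be the field of constants, $k_n$ its extension of degree $n$, and $F$ the $q$-Frobenius. Put $\mathrm{Gal}_K^{\rm geo}=\mathrm{Gal}_{K\bar k}$. Gonality and étale cohomology of varieties are taken over the algebraic closure. We write $\ell$ for a prime different from $p$, and identify $\bar{\mathbb Q}_\ell$ with $\mathbb C$.

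For a variety $V$, let $\pi'(V)$ be the maximal prime-to-$p$ quotient of its geometric fundamental group, and $\Pi'(V)$ the corresponding quotient of $\pi_1(V)$. A *$p'$-section* is a section of $\Pi'(V)\to \mathrm{Gal}_K$. Put $\hat{\mathbb Z}'=\prod_{\ell\neq p}\mathbb Z_\ell$, and let $T'A$ be the prime-to-$p$ Tate module of an abelian variety $A$.

The letter $Z$ denotes a curve over $k$ of genus $g\geq2$, embedded in its Jacobian $J$ by a point $o\in Z(k)$. We put $W_m=Z+\dots+Z$, with $m$ summands. A character $\chi$ of $J(k_n)$ is identified with its Lang sheaf on $J_{k_n}$, and $\mathbb E_\chi$ denotes an average over characters. For any prime, the corresponding primary part of $J(k_n)$ stays in a fixed finite group as long as the power of that prime dividing $n$ is bounded.

## 2. Background on sections

A *neighbourhood* of a section $s$ is the cover attached to an open subgroup containing the image of $s$. The inverse limit of the $\bar K$-points of the neighbourhoods carries an action of $\mathrm{Gal}_K$. The section comes from $X(K^{\rm perf})$ exactly when this action has a fixed point (compare [Tam]). We then call $s$ *geometric*.

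**Lemma 2.1.** *For a curve of genus at least 2, the map $h_{X/K}$ is injective. A section which becomes geometric over a finite extension is geometric.*

*Proof.* Two points with conjugate sections have conjugate sections at each closed point of some model of $K$. Their reductions agree by Lang's theorem for the Jacobian, so the points agree.

Applying this to neighbourhoods shows that an open subgroup of $\mathrm{Gal}_K$ has at most one fixed point in the limit above. A fixed point of an open normal subgroup is therefore fixed by $\mathrm{Gal}_K$. ∎

The next lemma is a weight argument in the style of Nakamura.

**Lemma 2.2.** *Let $E$ be a henselian discretely valued field of characteristic $p$ with finitely generated residue field $\kappa$. Let $C/\kappa$ be a proper geometrically connected curve, possibly singular or reducible. Every homomorphism $\mathrm{Gal}_E\to\Pi'(C)$ over $\mathrm{Gal}_\kappa$ kills inertia.*

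*Proof.* The image $I$ of inertia is a quotient of $\hat{\mathbb Z}'(1)$. Let $\Delta\subset\pi'(C)$ be open and characteristic. Then $\Delta I$ is the group $\pi'$ of an étale cover of $C$ defined over $\kappa$. Its maximal abelian pro-$\ell$ quotient is torsion-free, with weights $0$ and $-1$, whereas $\mathbb Z_\ell(1)$ has weight $-2$. Thus $I$ dies in every abelian quotient of $\Delta I$, including $\Delta I/\Delta$. So $I\subset\Delta$ for every $\Delta$. ∎

Let $B/k$ be a curve of genus at least 2 with a point $b_0\in B(k)$, and let $\varphi\colon\pi_1(B)\to\Pi'(Z)$ be a homomorphism over $\mathrm{Gal}_k$. It induces a map $u\colon T'J_B\to T'J$, which lies in $\mathrm{Hom}_k(J_B,J)\otimes\hat{\mathbb Z}'$ by Tate's theorem. We let $u$ act on $J_B(\bar k)$, by zero on the $p$-part.

The cocycles with values in $T'J$ defined by $\varphi$ and by $u$ agree geometrically. They therefore differ by some $c_0\in H^1(k,T'J)\subset J(k)$. If $\chi$ is a character of $J(k_n)$ of order prime to $p$, then the trace of $\varphi^*\chi$ at $b\in B(k_{nm})$ is $\chi(v(b))$, where
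$$v(b)=u(D_b-mb_0)+mc_0,\qquad D_b=b+F^nb+\dots+F^{n(m-1)}b. \tag{2.1}$$

The *degree* $\delta\in\hat{\mathbb Z}'$ of $\varphi$ is the scalar by which it acts on geometric $H^2(-,\hat{\mathbb Z}'(1))$. Cup products show that $u$ determines $\delta$.

**Lemma 2.3.** *Suppose that the $\ell$-component of $\delta$ is non-zero. Then $H^1(Z,\chi)\to H^1(B,\varphi^*\chi)$ is injective for every finite order character $\chi\colon\pi'(Z)\to\bar{\mathbb Q}_\ell^\times$. The geometric image of $\varphi$ is open.*

*Proof.* Pullback multiplies the perfect pairing between $H^1(Z,\chi)$ and $H^1(Z,\chi^{-1})$ by $\delta$, so it is injective. The same argument applies to any cover of $Z$ to which $\varphi$ lifts geometrically, and bounds its genus by that of $B$. This bounds the index of the image. ∎

Now let $s$ be a $p'$-section of a curve $Y/K$, and let $y\in Y(K)$. The difference between $s$ and the section of $y$ gives a cocycle with values in $T_\ell J_Y$. Let $\kappa_y\in H^1(K,V_\ell J_Y)$ be its class. The vanishing of $\kappa_y$ is unaffected by finite extensions, so it makes sense for $y\in Y(\bar K)$.

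The cocycle restricts to a homomorphism on the kernel of $\mathrm{Gal}^{\rm geo}_K\to \mathrm{GL}(T_\ell J_Y)$. Call its image $R_y$.

**Lemma 2.4.** *We have $\kappa_y=0$ if and only if $R_y=0$. If $\kappa_y=\kappa_{y'}=0$, then $y-y'$ is torsion.*

*Proof.* Clearly $\kappa_y=0$ implies $R_y=0$. The geometric monodromy group of $V_\ell J_Y$ has semisimple Lie algebra [Del, 1.3.9, 3.4.1]. Its $H^1$ with coefficients in $V_\ell J_Y$ therefore vanishes, by the theorems of Lazard and Whitehead. So if $R_y=0$, then $\kappa_y$ comes from $H^1(k,(V_\ell J_Y)^{\mathrm{Gal}_K^{\rm geo}})$, which is zero by weights.

Finally, $\kappa_y-\kappa_{y'}$ is the Kummer class of $y-y'$, and $J_Y(K)$ is finitely generated. ∎

## 3. Results on character sums

### 3.1. Equidistribution

For a complex $M$ on $J$ with trace function $t_M$, put $S(M,\chi)=\sum_{x\in J(k_n)}t_M(x)\chi(x)$. A statement holds for *generic* $\chi$ if it fails for a proportion $O(q^{-n})$ of the characters of $J(k_n)$. A perverse sheaf is *negligible* if its Euler characteristic is zero.

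The following builds on work of Katz and Krämer–Weissauer. See [FFK], Theorem 1, Chapters 3–4, and the section "Objects with finite arithmetic tannakian groups on abelian varieties".

**Theorem 3.1.** *Let $M$ be a geometrically simple perverse sheaf on $J$, pure of weight zero, with Euler characteristic $r$.*

1. *For generic $\chi$, the cohomology of $M\otimes\chi$ is concentrated in degree zero. Its Frobenius eigenvalues define a conjugacy class $\Theta_\chi$ in $\mathrm U(r)$.*
2. *Let $r>0$. Modulo negligible objects, $M$ generates under convolution the category of representations of a reductive group $G\subset\mathrm{GL}_r$. A representation $\rho$ of $\mathrm{GL}_r$ gives a pure perverse sheaf $\rho(M)$ of weight zero without negligible constituents, and $S(\rho(M),\chi)=\operatorname{tr}\rho(\Theta_\chi)$ for generic $\chi$.*
3. *In Cesàro mean over $n$, the classes $\Theta_\chi$ are equidistributed for the image of Haar measure on a maximal compact subgroup of $G$.*
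4. *If $\rho(G)$ is finite, then $\rho(M)$ has finite support.*

We use it through Larsen's fourth moment argument, as in [FFK].

**Lemma 3.2.** *Suppose also that $M$ has infinite support and that $\limsup_n\mathbb E_\chi|S(M,\chi)|^4\le2$. If $r>0$, then $G$ is infinite and contains $\mathrm{SL}_r$. In all cases, the proportion of $\chi$ for which $H^0(J,M\otimes\chi)$ has a Frobenius eigenvalue in a given finite set tends to zero in Cesàro mean.*

*Proof.* The cases $r=0$ and $r=1$ follow from (1), (3) and (4).

Let $r\geq2$. By (3), $\mathfrak{sl}_r$ is an irreducible representation of $G$, and this remains true over every finite extension of $k$. So the image of $G$ in $\mathrm{PGL}_r$ is either finite or everything. If it is finite, the sheaf attached to $\mathfrak{sl}_r$ has finite support. Over a finite extension it then has a subobject of dimension one, a contradiction.

Hence $G\supset\mathrm{SL}_r$. The eigenvalue condition is closed and has measure zero in each coset of $\mathrm{SU}(r)$. ∎

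### 3.2. Sums over a curve

Suppose that $Z$ is not hyperelliptic. Let $P=\bar{\mathbb Q}_\ell[1](1/2)$ on $Z\subset J$, and put $N=2g-2$. The equation $x_1+x_2=x_3+x_4$ has only the obvious solutions on $Z$. Lemma 3.2 therefore gives $G\supset\mathrm{SL}_N$ over every finite extension of $k$.

Consequently the sheaf $P_\rho$ attached to a dominant weight $\rho=(\rho_1,\dots,\rho_N)$ of $\mathrm{GL}_N$ is geometrically simple. Its support is infinite unless all the $\rho_i$ are equal. These are Weissauer's Brill–Noether sheaves. Put $|\rho|=\sum\rho_i$.

**Lemma 3.3.** *Suppose that $|\rho|=m\geq1$ and that $Z$ has gonality greater than $2m+2$. If the support of $P_\rho$ has dimension at most $m$, then it is $W_m$.*

*Proof.* Work over $\bar k$. Let $\sigma_i\colon Z^i\times Z^i\to J$ send $(x,y)$ to $\sum x_a-\sum y_a$. Then $A_i=R\sigma_{i*}\bar{\mathbb Q}_\ell[2i]$ corresponds to the representation $\mathfrak{gl}_N^{\otimes i}$.

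We claim that a simple perverse summand of $A_{m+1}$ whose support $V$ has dimension at most $2m$ occurs in some $A_j$ with $j\le m$. Write the generic point of $V$ as $[D-D']$, with $D,D'$ disjoint and effective of degree $j\leq m+1$. By the gonality bound, the fibre of $\sigma_{m+1}$ consists of the orderings of pairs $(D+E,D'+E)$ with $E$ effective. It has dimension $m+1-j$.

This fibre has non-zero cohomology in degree $2m+2-\dim V$, so $\dim V\geq 2j$. Thus $V=W_j-W_j$ and $j\le m$, and the summand occurs in the top cohomology of the fibre. The components of the fibre are defined over the function field of $Z^j\times Z^j$. The claim follows by Frobenius reciprocity.

Filter $\mathrm{End}(\rho)$ by the images of the standard filtration of the enveloping algebra of $\mathfrak{gl}_N$. Each graded piece is a quotient of the previous one tensored with $\mathfrak{gl}_N$. Every constituent has support of dimension at most $2m$. Geometrically isomorphic simple objects differ by a constant twist, so they agree on $\mathrm{SL}_N$. The claim and induction now show that every constituent occurs in $\mathfrak{gl}_N^{\otimes m}$.

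Apply this to the highest weight of $\mathrm{End}(\rho)$. If $c$ is an integer median of the $\rho_i$, we get
$$\sum_i|\rho_i-c|=\sum_{i\le N/2}(\rho_i-\rho_{N+1-i})\le m.$$
Then $|m-Nc|\leq m$, and $N>2m$ forces $c=0$. It follows that $\rho$ is a partition of $m$. So $P_\rho$ is a summand of the direct image under the finite map $Z^m\to W_m$, and its support is $W_m$. ∎

### 3.3. Sums over a surface

Let $d\colon Z\times Z\to J$ be the difference map, and $\Delta$ the diagonal.

**Lemma 3.4.** *Let $Z$ have gonality greater than 4. Let $\mathcal F$ be a geometrically irreducible sheaf with finite monodromy on a dense open subset of $Z\times Z$, with inclusion $j$. Suppose that, geometrically:*

- *(a) $\mathcal F$ is not an external product;*
- *(b) exchanging the factors does not carry $\mathcal F$ to its dual;*
- *(c) $H^2(\Delta,j_*\mathcal F)=0$.*

*Then $M=Rd_*\mathrm{IC}(\mathcal F)(1)$ satisfies the hypotheses of Lemma 3.2.*

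*Proof.* The map $d$ contracts $\Delta$ to $0$ and is injective elsewhere. The complex $\mathrm{IC}(\mathcal F)$ has $j_*\mathcal F$ in degree $-2$ and a sheaf with finite support in degree $-1$. By (c), the stalk of $M$ at $0$ lies in negative degrees. The decomposition theorem and relative hard Lefschetz [BBD] then show that $M$ is a geometrically simple perverse sheaf, with support $Z-Z$.

Put $Q=q^n$. Let $\tau$ be the matrix indexed by $Z(k_n)$ whose off-diagonal entries are $Q^{-1}t_{j_*\mathcal F}(x,y)$ and whose diagonal is zero. Then
$$S(M,\chi)=\sum_{x,y}\tau(x,y)\chi(x-y)+O(Q^{-1/2}).$$
The fourth moment of the sum is a sum over solutions of
$$x_1+x_2+y_3+y_4=y_1+y_2+x_3+x_4\quad\text{in }J.$$
By the gonality bound, the two sides agree up to a permutation in $S_4$. Overlaps between permutations contribute $O(Q^{-1})$. Each permutation contributes a product, over its cycles, of traces of words in $\tau$ and its adjoint $\tau^*$. A fixed point gives zero. Bounding the 4-cycles by Hölder's inequality, we find that the moment is
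$$2\operatorname{tr}(\tau\tau^*)^2+|\operatorname{tr}\tau^2|^2+O\big(\operatorname{tr}((\tau\tau^*)^2)\big)+o(1).$$

Deligne's estimates give $\operatorname{tr}(\tau\tau^*)\to1$ by irreducibility, and $\operatorname{tr}\tau^2\to0$ by (b). They also show that
$$\operatorname{tr}((\tau\tau^*)^2)=\sum_{y,y'}\Big|\sum_x\tau(x,y)\overline{\tau(x,y')}\Big|^2$$
tends to zero, unless the restrictions of $\mathcal F$ to $Z\times\{y\}$ and $Z\times\{y'\}$ share a geometric constituent for generic $(y,y')$.

In that case, fix a general $y'\in Z(\bar k)$ and let $\mathcal G$ be such a constituent. The evaluation map from $\mathcal G\boxtimes\mathrm{Hom}(\mathcal G,\mathcal F_y)$ to $\mathcal F$ is injective and non-zero, so it is an isomorphism. This contradicts (a). ∎

We also need a generic vanishing statement with finite coefficients.

**Lemma 3.5.** *Let $S/\bar k$ be a smooth connected quasi-projective surface, and $h\colon S\to J$ a map with two-dimensional image. Fix a very ample divisor $H$ on $J$. Let $\alpha\colon J\to J$ be an étale isogeny such that $\alpha^*H-RH$ is nef, where $R\geq1$. Then each component $S'$ of the pullback of $\alpha$ to $S$ satisfies*
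$$\dim H^1(S',\mathbb F_\ell)\le 2+C\deg(\alpha)/R,$$
*with $C$ independent of $\alpha$ and $R$.*

*Proof.* Choose a smooth compactification $\bar S$ whose boundary $\partial$ is a divisor. The map $h$ extends to it. We obtain an étale cover $\pi\colon\bar S'\to\bar S$ and a map $h'\colon\bar S'\to J$ with $\alpha h'=h\pi$.

Let $D$ be the reduced pullback under $h'$ of a general member of $|H|$. Bertini's irreducibility theorem [Jou, 6.3] holds in every characteristic. It shows that $D$ is irreducible, and so is its preimage in the maximal elementary abelian $\ell$-cover of $S'$. Hence $H^1(S',\mathbb F_\ell)$ injects into $H^1$ of the normalisation of $D\cap S'$. By adjunction, its dimension is at most
$$2+D^2+D\cdot\pi^*(K_{\bar S}+\partial).$$

The classes $D$ and $\pi^*h^*H-RD$ are nef. So for each nef class $A$ on $\bar S$ we have $D\cdot\pi^*A\le \deg(\alpha)(h^*H\cdot A)/R$, and also $D^2\le D\cdot\pi^*h^*H$. Take $A=h^*H$, and then take an ample $A$ with $A-K_{\bar S}-\partial$ ample. ∎

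## 4. Maps to constant curves

### 4.1. Homomorphisms of non-zero degree

For related results about isomorphisms, or under local hypotheses, see [ST, CV2]. Here we cannot assume that Frobenius elements go to Frobenius elements.

**Proposition 4.1.** *Let $\varphi\colon\pi_1(B)\to\Pi'(Z)$ have non-zero degree. After extending $k$, replacing $Z$ by a Galois étale cover of degree prime to $p$, and replacing $B$ by a component of the induced cover, the following hold. The gonality of $Z$ exceeds 4, and $u=F^\mu h_*$ for some $\mu\in\hat{\mathbb Z}$ and some non-constant $h\colon B\to Z$.*

*Proof.* **Step 0: preparations.** Choose an integer $m_0>(g_B-1)/(g-1)$. Passing to covers as in the statement does not increase this ratio. We arrange that $Z$ has gonality greater than $4m_0^2$ by pulling back multiplication by a large prime $\ell'$ on $J$.

This works by a standard argument. Suppose that the cover has a function of bounded degree. Its conjugates generate a subfield of bounded index, whose genus is bounded by Castelnuovo's inequality. The group $(\mathbb Z/\ell')^{2g}$ acts faithfully on that subfield, which is impossible for large $\ell'$.

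By the theorem of de Franchis–Severi, we can extend $k$ so that every non-constant point of $Z$ over $\bar k(B)^{\rm perf}$ has the form $F^ah$. Here $a\in\mathbb Z$, and $h$ lies in a finite set $\mathcal H$ of $k$-morphisms $B\to Z$.

Fix $n_0\geq1$, and let $n\to\infty$ through the multiples of $n_0$ with $p\nmid n/n_0$. The $p$-part $\Omega_n$ of $J(k_n)$ lies in a fixed finite $F$-stable $p$-group $\Omega$. In this proof, $\chi$ runs over the characters of $J(k_n)/\Omega_n$.

For $1\le m<m_0$, let $\nu(x)$ count the points $b\in B(k_{nm})$ with $v(b)\equiv x \bmod\Omega_n$, where $v$ is as in (2.1). By Lemma 2.3, only boundedly many $\chi$ have $\varphi^*\chi$ geometrically trivial. Call these *exceptional*. Since $m<g$, Parseval's identity and Weil's bound give
$$\sum_{x\in J(k_n)}\nu(x)^2=O(q^{nm}). \tag{4.1}$$

**Step 1: many classes $v(b)$ are effective.** Let $\mathcal P$ be the set of pairs $(b,E)$, where $b\in B(k_{nm})$ and $E$ is an effective $k_n$-rational divisor of degree $m$ on $Z$ with
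$$v(b)\equiv[E-mo]\bmod\Omega_n .$$
We claim that for some $m<m_0$ and infinitely many $n$,
$$\#\mathcal P\ge cq^{nm},\qquad\text{with } c>0\text{ independent of }n_0. \tag{4.2}$$

For non-exceptional $\chi$, let $\alpha_1,\dots,\alpha_N$ and $\beta_1,\dots,\beta_{N'}$ be the Frobenius eigenvalues on $H^1(Z,\chi)$ and $H^1(B,\varphi^*\chi)$, divided by $q^{n/2}$. Then $N'<m_0N$. By Lemma 2.3, the first multiset is contained in the second.

The Fejér kernel $\mathcal K(x)=\sum_{|m|<m_0}(1-|m|/m_0)x^m$ is non-negative on the unit circle. Writing $p_m$ for the power sums, we obtain
$$NN'+2\,\mathrm{Re}\sum_{m=1}^{m_0-1}\Big(1-\frac m{m_0}\Big)p_m(\beta)\overline{p_m(\alpha)}=\sum_{i,j}\mathcal K(\beta_j/\alpha_i)\ \ge\ \Psi(\alpha), \tag{4.3}$$
where $\Psi(\alpha)=\sum_{i,j}\mathcal K(\alpha_j/\alpha_i)$.

On scalar matrices, $\Psi$ equals $m_0N^2>NN'$. Let $\Phi$ be a high even power of $|\operatorname{tr}|$, normalised to have integral 1 on $\mathrm U(N)$. It concentrates near the scalars, so we may assume $\int\Phi\Psi>NN'$.

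In the averages below we may replace $\operatorname{tr}\rho(\Theta_\chi)$ by $S(P_\rho,\chi)$ and restore the exceptional characters, at a cost of $o(1)$. Indeed, $P_\rho$ is geometrically a summand of a convolution of copies of $P$ and its dual. So $S(P_\rho,\chi)$ is bounded for $\chi\ne1$ by the Künneth formula, while $S(P_\rho,1)=O(q^{ng/2})$. The normalised character sum giving $p_m(\beta)$ is always $O(q^{nm/2})$, and $m<g$.

The functions $\Phi$ and $\Phi\Psi$ are combinations of characters with $|\rho|=0$. For such $\rho\neq0$, the average of $S(P_\rho,\chi)$ is $\sum_{x\in\Omega_n}t_{P_\rho}(x)=O(q^{-n/2})$. So the averages of $\Phi$ and $\Phi\Psi$ tend to their integrals.

Multiply (4.3) by $\Phi$ and average. Each $\Phi p_m$ is a combination of characters with $|\rho|=m$. Hence, for large $n$,
$$q^{-nm/2}\sum_{x\in J(k_n)}\nu(x)\,|t_{P_\rho}(x)|\geq c' \tag{4.4}$$
for some $m<m_0$ and some $\rho$ with $|\rho|=m$ from a finite list. Neither the list nor $c'>0$ depends on $n_0$.

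Let $V$ be the support of $P_\rho$. On a dense open subset $V^\circ$ we have $|t_{P_\rho}|\le Cq^{-n\dim V/2}$, where $C$ is the generic rank. The support conditions for an intersection complex give $\sum_{x\notin V^\circ}|t_{P_\rho}(x)|^2=O(q^{-n})$. By (4.1), the points outside $V^\circ$ contribute $o(1)$ to (4.4). So do the points of $V^\circ$ if $\dim V>m$. Lemma 3.3 therefore gives $V=W_m$, and (4.2) follows.

**Step 2: a homomorphism of small degree.** Let $\Lambda=\mathrm{Hom}_k(J_B,J)$, with the Rosati norm. Then $\|Fw\|=q^{1/2}\|w\|$. Choose $u_n\in\Lambda$ which agrees with $u$ on $J_B(k_n)$ modulo $\Omega_n$.

Fix $\varepsilon>0$, and apply the pigeonhole principle to the points $F^j(F^n-1)^{-1}u_n$ of the torus $\Lambda_{\mathbb R}/\Lambda$. We obtain integers $0\le j'<j\le R(\varepsilon)$ and an element $\xi\in\Lambda$ such that
$$w=(F^j-F^{j'})u_n-(F^n-1)\xi$$
has norm at most $2\varepsilon q^{n/2}$. For $(b,E)\in\mathcal P$ we have
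$$w(D_b-mb_0)\in[F^jE-F^{j'}E]+\Omega. \tag{4.5}$$

Suppose that $w$ does not map $\mathrm{Sym}^mB$ into $W_m-W_m+\Omega$. That fixed subvariety is cut out by finitely many ample divisors. One of them pulls back to a divisor of degree $O(\|w\|^2)$ on $\mathrm{Sym}^mB$ containing all these $D_b$. This divisor has $O(\varepsilon^2q^{nm})$ points over $k_n$, which contradicts (4.2) for small $\varepsilon$. So the image lies in a single translate $W_m-W_m+\omega$.

At the generic point $\eta$ of $B$, write $w(\eta-b_0)=[A(\eta)-A'(\eta)]+\omega$, with $A,A'$ disjoint and effective of degree at most $m$. These divisors are unique by the gonality bound, so they are defined over $\bar k(B)^{\rm perf}$. Also $-\omega\in W_m-W_m$, because $w(0)=0$.

Now evaluate $w$ on a sum of $m$ independent generic points. The resulting linear equivalence is between effective divisors of degree at most $2m^2$, so it is an equality. The non-constant points of the $m$ copies of $A$ and $A'$ cannot cancel. Therefore $A$ and $A'$ each have non-constant part of degree at most one. It follows that
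$$w(b-b_0)=[h(b)-h'(b)]+\text{constant}, \tag{4.6}$$
where each of $h,h'$ either lies in $F^{\mathbb Z}\mathcal H$ or is the constant map $o$.

**Step 3: identifying $u$.** By (4.5) and (4.6), the divisors
$$F^jE-F^{j'}E-h(D_b)+h'(D_b),\qquad (b,E)\in\mathcal P,$$
lie in at most $\#\Omega$ linear equivalence classes. By the gonality bound, each class contains only one of them. They are therefore supported in a set $\Sigma\subset Z(\bar k)$ of bounded size. Add to $\Sigma$ all points of degree at most $mR(\varepsilon)$ over $k$.

There are $O(q^{n(m-1)})$ divisors $E$ for which $F^{j'}E$ meets $\Sigma$. By (4.1) they account for $o(q^{nm})$ pairs, which we discard.

For a remaining pair, $F^jE\neq F^{j'}E$. So some point has larger multiplicity in $F^{j'}E$ than in $F^jE$, and it must lie in $h'(D_b)$. In particular, $h'$ is non-constant. For all but $O(q^{nm/2})$ points $b$, the divisor $h'(D_b)$ is irreducible over $k_n$, and then $E=F^{-j'}h'(D_b)$.

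Thus the homomorphism
$$u-F^{-j'}h'_*\colon J_B(k_n)\to J(k_n)/\Omega_n$$
takes one and the same value on $D_b-mb_0$ for at least $(c-o(1))q^{nm}$ points $b$. By Weil's bound, its image has order at most $2/c$ for large $n$.

We conclude that there is an integer $C_0>0$ with the following property. For every $n_0$, there are $\mu\in\mathbb Z$ and $h\in\mathcal H$ such that $C_0(u-F^\mu h_*)$ kills the prime-to-$p$ part of $J_B(k_{n_0})$. By compactness, one pair in $\hat{\mathbb Z}\times\mathcal H$ works for all $n_0$. Since $J_B(\bar k)$ is divisible, $u=F^\mu h_*$. ∎

### 4.2. A relation between degrees

Proposition 4.1 says nothing when $\delta=0$, and gives no point when $\mu\notin\mathbb Z$. Non-isotriviality deals with both problems. We use Kummer covers of the complete quadrilateral, as in Hirzebruch's work on line arrangements.

**Lemma 4.2.** *Assume $(*)$, and let $Z$ be the Fermat curve of degree $e$. After a finite extension of $K$ and a further étale cover of $Y$, the following hold.*

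1. *The geometric $\ell$-adic monodromy of $J_Y$ is infinite.*
2. *There are non-constant maps $f_i\colon Y\to Z_K$ and integers $c_i$ with the following property. If $K=k(B)$ is a global field, then on some smooth projective surface $S\to B$ with generic fibre $Y$, the $f_i$ extend to morphisms $S\to Z$ and*
$$\sum_ic_if_i^*[\mathrm{pt}]=c\,[\mathrm{fibre}]\quad\text{in }H^2(S,\hat{\mathbb Z}'(1)),\qquad c\in\mathbb Z\setminus\{0\}.$$

*For general $K$, the relation in (2) holds after any good specialisation to a global field in which $\lambda$ remains non-constant.*

*Proof.* Adjoining an $e$-th root of a function whose divisor is divisible by $e$ gives an étale cover. So we may assume that $Y$ dominates the curve $y^e=t(t-1)/(t-\lambda)$. At a zero of $\lambda$, this curve degenerates to two rational curves meeting in $e$ points. This proves (1).

Put $X_1=t$, $X_2=t-1$ and $X_3=t-\lambda$. We may assume that $X_1/X_3=x_1^e$ and $X_2/X_3=x_2^e$ on $Y$. Consider the non-constant functions
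$$w_1=\frac{X_2}{X_3},\quad w_2=\frac{X_3}{X_1},\quad w_3=\frac{X_1}{X_2},\quad w_4=\frac{X_1(X_3-X_2)}{X_2(X_3-X_1)},\quad w_{\zeta,\xi}=\frac{\xi(x_1-\zeta)}{\zeta(x_2-\xi)},$$
where $\zeta,\xi\in\mu_e$.

For each of them, the divisors of $w$ and $1-w$ are divisible by $e$. This is immediate for the first four. For the others, the functions $x_1-\zeta$, $x_2-\xi$ and $\zeta x_2-\xi x_1$ have the same polar divisor. They vanish only above $t=\infty$, and then to the same order as $1/t$.

On a further étale cover, each $w$ therefore lifts to a map $f=(w^{1/e},(1-w)^{1/e})$ to $Z$. Write $[w]$ for the class of $w^*\mathcal O(1)$ on a sufficiently blown-up model $S$. Then $[w]=e^2f^*[\mathrm{pt}]$.

Let $H$ be the pullback of the class of a line under $(X_1:X_2:X_3)$. The functions $w_1,w_2,w_3,\lambda$ define the pencils of lines through the three coordinate points and $(1:1:1)$. The function $w_4$ defines the pencil of conics through these four points. Computing on their blow-up gives
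$$[w_1]+[w_2]+[w_3]+[\lambda]=[w_4]+2H.$$

In the plane $(x_1:x_2:1)$, the functions $w_{\zeta,\xi}$ define the pencils of lines through the $e^2$ points $(\zeta:\xi:1)$. The function $\lambda$ defines a pencil of degree $e$ with exactly these base points, and $H$ is $e$ times the class of a line. Hence
$$\sum_{\zeta,\xi}[w_{\zeta,\xi}]=(e-1)H+[\lambda].$$
Eliminating $H$ gives
$$(e+1)[\lambda]=2\sum_{\zeta,\xi}[w_{\zeta,\xi}]-(e-1)\big([w_1]+[w_2]+[w_3]-[w_4]\big).$$
Finally, $[\lambda]=\deg(\lambda)[\mathrm{fibre}]$, and $\deg(\lambda)>0$. ∎

**Definition 4.3.** Let $s$ be a $p'$-section of $Y/K$. A *constant image* of $s$ is a pair $(f,z)$, where $f\colon Y\to Z_K$ is a non-constant map to a constant curve of gonality greater than 4, and $z\in Z(K)$ is a non-constant point. We require $\varphi=f_*s$ and the section of $z$ to induce the same homomorphism $\mathrm{Gal}_K^{\rm geo}\to T'J$.

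If $K=k(B)$, then $\varphi$ factors through $\pi_1(B)$ by Lemma 2.2, and its degree is $\deg z\neq0$. A constant image remains one under finite extensions of $K$, and on any étale cover to which the section lifts.

**Proposition 4.4.** *Let $K$ be a global field, and let $Y$ be as in Lemma 4.2. Every $p'$-section of $Y$ has a constant image, after a finite extension of $K$ and passage to the pullback under some $f_i$ of a prime-to-$p$ Galois étale cover of $Z$.*

*Proof.* We may assume $g_B\ge2$. At each place $v$, the map from the decomposition group to $\Pi'(S)$ factors through $\Pi'(S_v)$, where $S_v$ is the fibre. By Lemma 2.2, the section therefore induces a homomorphism $\pi_1(B)\to\Pi'(S)$. Let $\delta_i$ be the degree of its composite with $f_i$.

For $a$ prime to $p$, the map $H^2(\pi'(S),\mu_a)\to H^2(S,\mu_a)$ is injective. So the relation of Lemma 4.2 holds in group cohomology. Pulling it back to $B$ gives $\sum c_i\delta_i=c$.

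By Proposition 4.1, each non-zero $\delta_i$ is a positive rational multiple of $p^{\mu_i}$, with $\mu_i\in\hat{\mathbb Z}$. Here $\mu_i$ is a positive integer multiple of the exponent $\mu$ in that proposition. Clearing denominators gives
$$\sum_i d_ip^{\mu_i}=d_0\quad\text{in }\hat{\mathbb Z}',\qquad d_i\in\mathbb Z,\quad d_0\in\mathbb Z\setminus\{0\}.$$

Suppose that no $\mu_i$ is an integer. Given $R$, we can choose a large $n$ such that each $\mu_i$ is congruent modulo $n$ to an integer $j_i$ with $R<j_i<n-R$. Then $\sum d_ip^{j_i}\equiv d_0 \pmod{p^n-1}$. For large $R$, the two sides differ by less than $p^n-1$, so they are equal. This gives $p^R\mid d_0$ for all large $R$, which is absurd.

So some $\mu_i$ is an integer. The corresponding $\mu$ is an integer too, as $\hat{\mathbb Z}/\mathbb Z$ is torsion-free. Take $z=F^\mu h$, which is defined over a purely inseparable extension. ∎

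## 5. Lifting a point along a ramified map

**Proposition 5.1.** *Let $K=k(B)$ be a global field, and let $s$ be a $p'$-section of $Y/K$ with a constant image $(f,z)$. Suppose that $J_Y$ has infinite geometric $\ell$-adic monodromy. Then $\kappa_y=0$ for some $y\in f^{-1}(z)$.*

*Proof.* Extend $K$ so that $g_B\ge2$ and all points of $f^{-1}(z)$ are rational. Put $\pi=\pi_1(Y_{\bar K})$ and $T=T_\ell J_Y$. By Lemma 2.4, we may suppose for a contradiction that every $R_y$ is non-zero.

**Step 1: choosing a character $\psi$.** The map $(f,z)$ makes the function field of $Y_{K\bar k}$ a finite extension of $\bar k(Z\times Z)$. Let $\Gamma_Y\subset\Gamma$ be their absolute Galois groups. Choose an open normal subgroup $\Gamma_0$ of $\Gamma$ which lies in $\Gamma_Y$ and is stable under exchanging the factors. Let $A_1$ and $A_2$ be the kernels of the maps from $\Gamma_0$ to the Galois groups of the second and first factors, respectively. Both are normal in $\Gamma$.

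The group $A_1$ maps onto an open subgroup $T_1\subset T$. The group $A_2$ maps onto an open subgroup $G_1\subset\mathrm{Gal}^{\rm geo}_K$. So the image $R_0$ of $[[A_1,A_2],A_2]$ in $T$ contains $(\gamma-1)(\gamma'-1)T_1$ for all $\gamma,\gamma'\in G_1$. The geometric monodromy is infinite and semisimple, so $R_0\ne0$.

Choose a linear form $T\to\mathbb Z_\ell$ which is non-zero on $R_0$ and on every $R_y$. Reducing it modulo a large power $\ell^a$ gives a finite order character $\psi$ of $T$ which is non-trivial on all these subgroups. Replace $K$ by $K(J_Y[\ell^a])$. Extend $\psi$ to $\pi_1(Y)$ by requiring $s^*\psi=1$. Then $y^*\psi$ is geometrically non-trivial for every $y\in f^{-1}(z)$.

Choose an affine open $U\subset Z$ so small that the following hold:

- $Y$ extends to a smooth proper family $\mathcal Y$ over $B^\circ=z^{-1}(U)$, on which $\psi$ is lisse;
- the map $\omega=(f,z)\colon\mathcal Y\to Z\times U$ is finite;
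- the set $\omega^{-1}(\Delta)$ is the disjoint union of the sections $y$.

Extend $k$ so that the generic constituents $\mathcal F$ of $\omega_*\psi$ are geometrically irreducible.

We claim that each $\mathcal F$ satisfies the hypotheses of Lemma 3.4. Its restriction to $A_1$ contains $\psi$, so by Clifford's theorem $A_1$ acts through an abelian quotient. If (b) failed, then $A_2$ would also act through an abelian quotient. If (a) failed, then the actions of $A_1$ and $A_2$ would commute. In either case $[[A_1,A_2],A_2]$ would act trivially, contrary to $\psi(R_0)\neq1$. For (c), the group $H^2(\Delta,j_*\mathcal F)$ is a summand of $\bigoplus_yH^2_c(B^\circ,y^*\psi)=0$.

Consider the groups
$$H_\chi=H^2_c\big(\mathcal Y,\ \psi\otimes(f-z)^*\chi\big)(1).$$
The extension by zero of $\omega_*\psi[2](1)$ to $Z\times Z$ is perverse. It surjects onto $\bigoplus\mathrm{IC}(\mathcal F)(1)$, with kernel of negative weights. So every Frobenius eigenvalue of absolute value 1 on $H_\chi$ occurs on $H^0(J,M\otimes\chi)$, for one of the sheaves $M=Rd_*\mathrm{IC}(\mathcal F)(1)$. Lemmas 3.2 and 3.4 now give:

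> **(5.1)** For each $e_0\geq1$, the proportion of characters $\chi$ of $J(k_n)$ for which $H_\chi$ has a Frobenius eigenvalue in $\mu_{e_0}$ tends to zero in Cesàro mean.

**Step 2: the section gives non-split extensions.** Let $n$ be prime to $p\ell$. The characters $\chi$ of order prime to $p\ell$ then form a proportion bounded away from zero. Write $\bar\chi$ for the reduction of such a character to $\bar{\mathbb F}_\ell$.

By Lemma 2.3, $\varphi(\mathrm{Gal}_K^{\rm geo})$ contains an open normal subgroup $G_2$ of $\pi'(Z)$. Discard the boundedly many $\chi$ which are trivial on $G_2$ or on $\pi$. Also discard those for which
$$H^1(\mathcal Y,(f-z)^*\bar\chi^{-1})\ne0. \tag{5.2}$$

The latter form a proportion $O(q^{-n})$. To see this, apply Lemma 3.5 to $f-z\colon\mathcal Y\to J$ and the Lang isogeny $\alpha=F^n-1$. By Weil's theorem we can take $R=(q^{n/2}-1)^2$. Each group (5.2) injects into an eigenspace for the deck group on $H^1(S',\bar{\mathbb F}_\ell)$, and only boundedly many $\chi$ give the same eigenspace.

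For a remaining $\chi$, consider the character
$$L=\psi\cdot f^*\chi\cdot(\varphi^*\chi)^{-1}$$
of $\pi_1(Y_{Kk_n})$. It satisfies $s^*L=1$. Conjugation by $s$ makes $\mathrm{Gal}_{Kk_n}$ act on the space of cocycles $Z^1(\pi,L)$, and this action fixes the coboundary $L-1$. Dualising gives an extension
$$0\to V=H^1(\pi,L)^\vee\to Z^1(\pi,L)^\vee\to\bar{\mathbb Q}_\ell\to0. \tag{5.3}$$

We claim that (5.3) does not split over $\mathrm{Gal}^{\rm geo}_K$. The reduction $\bar L$ is geometrically $(f-z)^*\bar\chi$. It is non-trivial on $\pi$, so $H^2(\pi,\bar L)=0$ and forming integral cocycles commutes with reduction. It is therefore enough to show that $Z^1(\pi,\bar L)^\vee$ has no non-zero geometric invariants.

The subspace $H^1(\pi,\bar L)^\vee=H^1(\pi,\bar L^{-1})(1)$ has none. Indeed, by the Leray spectral sequence its invariants form the group in (5.2), which is zero.

Suppose then that $\theta$ is an invariant functional with $\theta(\bar L-1)=1$. For $c\in Z^1(\pi'(Z),\bar\chi)$ and $\gamma\in\varphi(\mathrm{Gal}^{\rm geo}_K)$, we have
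$$c(\gamma x\gamma^{-1})=\bar\chi(\gamma)c(x)-c(\gamma)(\bar\chi(x)-1).$$
Applying $\theta$ gives $c(\gamma)=(\bar\chi(\gamma)-1)\,\theta(f^*c)$. So restriction from $H^1(Z,\bar\chi)$ to $G_2$ is zero. But this restriction is injective, because $\bar\chi$ is non-trivial on $G_2$, and its source has dimension $2g-2$. This proves the claim.

**Step 3: the contradiction.** The representation $V$ is lisse on $B^\circ$ and pure of weight $-1$. At a point of $B^\circ$, the class of (5.3) restricts to a Frobenius-equivariant map $\mathbb Z_\ell(1)\to V$ on inertia, which must be zero. So (5.3) defines a non-zero Frobenius-invariant class in $H^1(B^\circ,V)$.

By Poincaré duality, Frobenius has eigenvalue 1 on
$$H^1_c(B^\circ,V^\vee(1))=H^2_c(\mathcal Y,L)(1).$$
The cocycles of $\varphi$ and $z$ differ by an element of the finite group $H^1(k,T'J)$. Let $e_0$ be its order. Then $L$ differs from $\psi\otimes(f-z)^*\chi$ by a constant character of order dividing $e_0$.

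Thus $H_\chi$ has an eigenvalue in $\mu_{e_0}$ for a proportion of $\chi$ bounded away from zero, for all large $n$ prime to $p\ell$. This contradicts (5.1). ∎

The next lemma will show that the points found in different covers determine a single point of the universal cover.

**Lemma 5.2.** *Let $f\colon Y\to Z_K$ and $z\in Z(K)$ be non-constant, and let $y\neq y'$ be points of $Y(K)$ above $z$. For a prime $\ell'$, let $Y'\to Y$ be the pullback of $[\ell']\colon J\to J$ along $f-z$. If $\ell'$ is large, then $Y'$ is geometrically connected, and the difference of a lift of $y$ and a lift of $y'$ is never torsion.*

*Proof.* Specialising to a curve on which $z$ is non-constant and $y\ne y'$, we may assume that $K$ is global. Connectedness holds because $\pi_1(Y_{\bar K})$ has open image in $T'J$.

Let $\mathcal Y\to B^\circ$ be a smooth proper model over an affine curve over $\bar k$, and put $S=\mathcal Y\setminus(y\cup y')$. Let $S'$ be the cover of $S$ given by $Y'$.

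Suppose that one difference of lifts is torsion. Its translates by $J[\ell']$ are $\ell'^{\,2g}$ torsion divisors with disjoint supports. Since $\mathrm{Pic}(B^\circ)$ is a torsion group, they give $\ell'^{\,2g}$ units on $S'$ which are independent modulo constants. Kummer theory gives $\dim H^1(S',\mathbb F_\ell)\ge\ell'^{\,2g}$. But Lemma 3.5, with $R=\ell'^{\,2}$, bounds this dimension by $O(\ell'^{\,2g-2})$. ∎

## 6. The section conjecture

### 6.1. Global function fields

*Proof of Theorem 1.3 when $K$ is global.* Injectivity is Lemma 2.1. Let $s$ be a section. By the same lemma, we may extend $K$ and pass to étale covers to which $s$ lifts. By Lemma 4.2 and Proposition 4.4, we may thus assume that $s$ is a section of a curve $Y$ with infinite geometric monodromy, and that it has a constant image $(f,z)$.

For each neighbourhood $Y'$ of $s$, put
$$\Xi(Y')=\{y\in Y'(\bar K): y\text{ lies above }z\text{ and }\kappa_y=0\}.$$
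These sets are finite, Galois-stable and compatible with the transition maps. They are non-empty by Proposition 5.1. So their inverse limit $\Xi$ is non-empty.

By Lemma 2.4, any two elements of $\Xi$ have torsion difference in every neighbourhood, and hence in every finite étale cover of $Y_{\bar K}$. If they were distinct in some neighbourhood, this would contradict Lemma 5.2. So $\Xi$ is a single point. It is fixed by $\mathrm{Gal}_K$, and $s$ is geometric. ∎

### 6.2. Finitely generated fields

To complete the proof of Theorem 1.3, it is enough to extend Propositions 4.4 and 5.1 to all $K$. By de Jong's theorem on alterations, we may take $K=k(\mathcal B)$ with $\mathcal B$ smooth and projective.

Let $\mathcal B^\circ$ be an open set over which $Y$ has a smooth proper model and all the data spread out. Then $\Pi'(Y)$ is pulled back from an extension of $\pi_1(\mathcal B^\circ)$ by the centre-free group $\pi'(Y)$. By Lemma 2.2 and purity of the branch locus, a $p'$-section descends to a section of that extension. It can therefore be restricted to any curve in $\mathcal B^\circ$. In the same way, each $\varphi=f_*s$ factors through $\pi_1(\mathcal B)$.

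*Proposition 4.4.* After extending $k$, choose a general smooth complete intersection curve $C\subset\mathcal B$. Then $\lambda$ is non-constant on $C$, and $C$ has connected preimage in every connected étale cover of $\mathcal B_{\bar k}$. Apply Proposition 4.4 over $C$. Replace $Z$ by the cover it produces, and replace $Y,\mathcal B,C$ by the induced covers.

The map $u\colon T'\mathrm{Alb}(\mathcal B)\to T'J$ is now induced on $J_C$ by a non-constant point $z_C\in Z(k(C)^{\rm perf})$. Since $J_C\to\mathrm{Alb}(\mathcal B)$ is surjective, there are an integer $a>0$ and a morphism $w\colon\mathcal B\to J$ with $w_*=au$.

The pullback under $w$ of an ample class comes from $H^2(\pi'(Z),\mathbb Q_\ell(1))$, so its square is zero. Hence $w(\mathcal B)$ is a curve. It equals $w(C)$, which is a translate of $[a]Z$.

No non-zero translation preserves $Z$, so $Z\to[a]Z$ is generically injective. Therefore, up to translation, $w=[a]\circ z$ for some non-constant $z\in Z(K^{\rm perf})$. Then $z_*=u$, as required.

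*Proposition 5.1.* The cocycles of the points $y\in f^{-1}(z)$ define a homomorphism from $\pi_1(\mathcal B^\circ_{\bar k})$ to $T^{f^{-1}(z)}\rtimes\mathrm{GL}(T)$. Its image is a compact $\ell$-adic Lie group, so its Frattini subgroup is open. By Bertini's theorem, there is a curve in $\mathcal B^\circ$ whose geometric fundamental group has the same image, and on which $z$ is non-constant. Proposition 5.1 over this curve gives $R_y=0$ for some $y$. Hence $\kappa_y=0$ over $K$.

The argument of §6.1 now applies unchanged. ∎

### 6.3. Hyperelliptic curves

*Proof of Theorem 1.2.* We verify $(*)$ with $e=4$, by a variant of the construction in [BT]. Work over $\bar K$. The double cover $X\to\mathbb P^1$ has at least six branch points. Since $X$ is non-isotrivial, some four of them have non-constant cross-ratio. Let $E$ be the double cover of $\mathbb P^1$ branched at these four. Take as its origin a point above a fifth branch point.

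The normalisation $X_1$ of $X\times_{\mathbb P^1}E$ is étale over $X$, by Abhyankar's lemma. The map $X_1\to E$ has even ramification indices above the origin. Let $Y\to X_1$ be a component of the pullback of $[2]\colon E\to E$. The resulting map $Y\to E$ has even ramification indices above $E[2]$.

Composing with $E\to E/\{\pm1\}=\mathbb P^1$ gives ramification indices divisible by 4 above four points. Their cross-ratio is non-constant, because $j(E)$ is. ∎

*Proof of Corollary 1.4.* Choose a non-constant function $x$ on the given curve. Choose a non-isotrivial genus 2 curve $y^2=f(x)$ such that $f(x)$ is not a square in the geometric function field of the given curve. Adjoin $\sqrt{f(x)}$. The resulting curve satisfies $(*)$, and so does every curve dominating it, by pulling back $Y$. ∎

**Question 6.1.** Does Conjecture 1.1 hold for a curve none of whose étale covers dominates a constant curve of genus at least 2? Both halves of our proof average over the characters of a constant Jacobian, so this case would need another method.
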